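\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\title{THE $u$-INVARIANT OF FIELDS OF GIVEN COHOMOLOGICAL DIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\begin{abstract}
Let $n\geq 3$ and $u\geq 2^n$. In every characteristic, we construct a field all of whose finite separable extensions have $u$-invariant $u$ and carry anisotropic $n$-fold, but no anisotropic $(n+1)$-fold, Pfister forms. In particular, every odd number $\geq 9$ is the $u$-invariant of a field of cohomological dimension $3$. In characteristic $\neq 2$, this completes the list of the possible finite pairs formed by the $\nu$-invariant and the $u$-invariant. The proof rests on a rationality theorem for cobordism classes over function fields of quadrics.
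\end{abstract}

\maketitle

Alexander Vishik compared rationality of cycles over a field and over the function field of a quadric (\cite{GPQ}) in order to construct fields with prescribed invariants. Two invariants are considered here. The first, $u(F)$, is the supremum of the dimensions of anisotropic nondegenerate quadratic forms over $F$. The second, $\nu(F)$, is the supremum of the integers $n$ for which there is an anisotropic $n$-fold quadratic Pfister form over $F$. If $F$ has characteristic $\neq 2$ and its absolute Galois group is a pro-$2$ group, then $\nu(F)$ is the cohomological dimension of $F$, by the Milnor conjecture (\cite{Voe}).

One always has $u(F)\geq 2^{\nu(F)}$. By a result of Elman and Lam, if $\nu(F)\leq 2$ and $1<u(F)<\infty$, then $u(F)$ is even (see \cite[Chapter XI, \S 6]{Lam}). Merkurjev realized every even value with $\nu(F)\leq 2$ (\cite{Mer}). Odd values came later: $9$ is due to Izhboldin (\cite{Izh}), and $2^r+1$ for $r>3$ to Vishik (\cite{Vu}, see also \cite{KarV}). Recently, Karpenko obtained all values other than $2^r-1$ and $2^r-3$, in every characteristic (\cite{Kar}). These statements give no upper bound for $\nu(F)$ beyond the trivial one. As far as we know, it was open whether arbitrarily large odd $u$-invariants occur in bounded cohomological dimension.

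We prove that, for $\nu\geq 3$, \emph{the inequality $u\geq 2^\nu$ is the only relation between the two invariants} (Theorem \ref{main}). This holds in every characteristic, including $2$, with no exceptional value of $u$. Moreover, both invariants can be prescribed on all finite separable extensions of the field at once.

To bound $\nu$, one must pass to function fields of Pfister quadrics of a fixed dimension, however large $u$ is. The rationality theorems of \cite{GPQ}, \cite{RIC} and \cite{Fino} do not allow this, since they need a quadric of dimension $>2m$ for a cycle of codimension $m$. We replace the bound on the codimension by a suitable choice of coefficients. The extra hypothesis of the integral theorems of Vishik \cite{RIC} and Fino \cite{Fino}, that the quadric contains a line over its function field, then suffices for all quadrics of dimension $\geq 7$ (Theorem \ref{tool}). No Steenrod or symmetric operation is used.

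\tableofcontents

\section{Preliminaries: cobordism in any characteristic}

By a \emph{smooth scheme} we mean a smooth quasi-projective scheme over a field. We write $\LL=\bigoplus_{j\geq 0}\LL_j$ for the Lazard ring and set $\LL_+=\bigoplus_{j>0}\LL_j$. Cohomology theories are graded by codimension, so that $\LL_j$ has codimension $-j$. An \emph{oriented theory} has pull-backs, projective push-forwards and Chern classes, subject to the usual axioms (\cite[\S 1.1]{LM}). The push-forward to the point is denoted by $\deg$.

In characteristic $0$, the following proposition lists known properties of algebraic cobordism. To reach characteristic $p$ without inverting $p$, we specialize from characteristic $0$, as Frankland--Spitzweck \cite{FS} and Primozic \cite{Pri} did for the Steenrod algebra.

\begin{prop}\label{theory}
Over every field $F$ there is an oriented theory $A$, compatible with homomorphisms of fields and commuting with filtered unions of fields, which has the following properties.
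\begin{enumerate}
\item[1)] The formal group law of $A$ gives an isomorphism $\LL\to A(\Spec F)$.
\item[2)] For $Z$ closed in a smooth scheme $Y$, the restriction $A(Y)\to A(Y\setminus Z)$ is surjective. If $Z$ is smooth, its kernel is the image of $A(Z)$. Pull-back along a Zariski locally trivial fibration in affine spaces is an isomorphism.
\item[3)] Let $Y\to X$ be a morphism of smooth schemes, with $X$ integral and with smooth generic fiber $Y_\eta$. Then $A(Y_\eta)$ is the colimit of the $A(Y\times_XU)$ over the nonempty open subschemes $U$ of $X$. In particular, $A(Y)\to A(Y_\eta)$ is surjective.
\item[4)] One has $A^b(Y)=0$ for $b>\dim Y$. The graded ring $A(Y)/\LL_+A(Y)$ is a quotient of $CH(Y)$, compatibly with push-forwards.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f_\bullet$ be the slice filtration over $\mathbb{Q}$. For $N\geq 0$, set $M_N=\MGL/f_{N+1}\MGL$. This is a commutative ring spectrum under $\MGL$, because the $(N+1)$-effective spectra form a tensor ideal among the effective ones. By the Hopkins--Morel theorem (\cite{Hoy}, \cite{Spi10}), $M_0$ is the motivic cohomology spectrum $H\ZZ$, and multiplication by $\LL_N$ identifies the fiber of $M_N\to M_{N-1}$ with $\Sigma^{2N,N}M_0\otimes\LL_N$.

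In characteristic $0$, set $E_N=M_N$. In characteristic $p$, set $E_N=i^*j_*M_N$, where $i$ and $j$ are the inclusions of the closed and of the generic point of $\Spec\ZZ_{(p)}$. This is a commutative ring spectrum over $\mathbb{F}_p$, oriented by the map $i^*\MGL\to i^*j_*j^*\MGL\to E_N$. Spitzweck's motivic cohomology spectrum over $\ZZ_{(p)}$ restricts to $H\ZZ$ at both points, and its image under $i^!$ is $\Sigma^{-2,-1}H\ZZ$ (\cite{Spi18}, see also \cite[\S 4]{FS}). Localization therefore gives a triangle
\[H\ZZ\longrightarrow E_0\longrightarrow\Sigma^{-1,-1}H\ZZ,\]
whose first arrow is a map of oriented ring spectra.

We pull $E_N$ back from the prime field to any smooth $F$-scheme $Y$. Such a scheme is a filtered limit, with affine transition maps, of smooth schemes over the prime field, and cohomology turns these limits into colimits. In every characteristic, we get that $E_0^{a,b}(Y)=0$ if $a>2b$ or $b<0$. We also get that $CH^b(Y)\to E_0^{2b,b}(Y)$ is surjective, and bijective for $b=0$. By induction on $N$, one has $E_N^{a,b}(Y)=0$ for $a>2b$, and there are exact sequences
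\begin{multline*}
E_{N-1}^{2b-1,b}(Y)\to E_0^{2(b+N),b+N}(Y)\otimes\LL_N\\
\to E_N^{2b,b}(Y)\to E_{N-1}^{2b,b}(Y)\to 0.
\end{multline*}
The second term vanishes for $b+N>\dim Y$. Hence $E_N^{2b,b}(Y)$ does not depend on $N$ for large $N$, and we define $A^b(Y)$ to be this group. An oriented ring spectrum defines an oriented theory compatible with base change (\cite{Deg}), so $A$ is such a theory.

The second arrow of the sequence is induced by multiplication, which gives 4). If $Y=\Spec F$, the second term is nonzero only for $N=-b$. It is then $\LL_N$, and the first term vanishes because it is built from $E_0$-cohomology in negative weights. This gives 1).

For the surjectivity in 2), it suffices to show that the group $E_N^{2b+1,b}$ of $Y$ with supports in $Z$ vanishes. By continuity, we may assume that $Y$ is smooth over the prime field. This field is perfect, so $Z$ has a stratification by smooth schemes. Purity and the Thom isomorphism then reduce the claim to the vanishing above. The remaining assertions are the Gysin sequence, homotopy invariance and continuity.
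\end{proof}

\begin{rem}\label{gen}
By 4) and descending induction on the codimension, the $\LL$-module $A(Y)$ is generated by homogeneous elements of codimensions $0,\dots,\dim Y$. If $Y$ is connected, the only generator needed in codimension $0$ is $1$. Elements of positive codimension are nilpotent.
\end{rem}

Let $\overline F$ be an algebraic closure of $F$ and set $\overline Y=Y_{\overline F}$. An element of $A(\overline Y)$ is \emph{rational} if it comes from $A(Y)$. Given a geometrically integral smooth scheme $X$, the element is \emph{$F(X)$-rational} if its image in $A(Y_{\overline F(X)})$ comes from $A(Y_{F(X)})$.

\section{Preliminaries: quadrics and correspondences}

Quadratic forms are nondegenerate in the sense of \cite[\S 7]{EKM}, so that all quadrics are smooth. In characteristic $2$ this allows odd dimensions. Let $[2](t)$ be the $2$-series of the universal formal group law, and set
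\[g(t)=[2](t)/t\in\LL[[t]].\]

Let $P\subset\PP(V)$ be a split quadric of dimension $D\geq 1$, given by a form $q$ with polar form $b_q$. Set $c=[D/2]$ and $e=[(D-1)/2]$, so that $c+e=D-1$. We fix a linear subspace $\PP(W)\subset P$ of the maximal dimension $c$. We write $t\in A^1(\PP(V))$ for the hyperplane class, $h$ for its restriction to $P$, and $l_j\in A(P)$, for $0\leq j\leq c$, for the class of a $j$-dimensional linear subspace of $\PP(W)$. Thus $hl_j=l_{j-1}$ and $hl_0=0$. The push-forward to $\PP(V)$ is given by
\begin{equation}\label{push}
h^i\mapsto g(t)\,t^{i+1},\qquad l_j\mapsto t^{D+1-j}.
\end{equation}
A \emph{reflection} is an isometry $w\mapsto w-b_q(w,v)q(v)^{-1}v$, where $q(v)\neq 0$.

The next lemma is the cobordism form of the usual description of $CH(P)$ (\cite[\S 68]{EKM}; compare \cite{GLPS}).

\begin{lemma}\label{split}
1) The elements $h^0,\dots,h^c,l_0,\dots,l_c$ form an $\LL$-basis of $A(P)$.

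2) Every linear subspace of $P$ of dimension $j\leq e$ has class $l_j$. Moreover, $g(h)\,l_e=h^{c+1}$.

3) Assume that $D=2c$ and set $\zeta=g(h)\,l_c-h^c$. Then $h\zeta=0$ and $\deg\zeta=0$. Every reflection $\sigma$ satisfies $\sigma^*l_c=l_c-\zeta$ and fixes the other elements of the basis. Every $c$-dimensional linear subspace of $P$ has class $l_c$ or $l_c-\zeta$.
\end{lemma}

\begin{proof}
The projection $P\setminus\PP(W)\to\PP(V/W^\perp)=\PP^c$ is a Zariski locally trivial fibration in affine spaces. Hence $A(P\setminus\PP(W))$ has basis $h^0,\dots,h^c$. The push-forward $A(\PP(W))\to A(\PP(V))$ is injective, so 1) follows from Proposition \ref{theory}~2).

By the grading, an element of dimension $\leq e$ is a combination of the $l_j$. It is therefore determined by its push-forward to $\PP(V)$, and 2) follows from \eqref{push}.

In 3), the equality $h\zeta=0$ follows from 2), and $\deg\zeta=0$ follows from \eqref{push}. Let $\sigma$ be the reflection in $v$. For $w\in W$ one has $q(w+sv)=s(b_q(w,v)+sq(v))$. Since $v\notin W=W^\perp$, the section of $P$ by $\PP(W\oplus\langle v\rangle)$ is the reduced union of the two distinct subspaces $\PP(W)$ and $\PP(\sigma W)$. Thus $\sigma^*l_c-h^c$ vanishes on $P\setminus\PP(W)$ and is a combination of the $l_j$. By \eqref{push}, it equals $(1-g(h))l_c$, that is, $\sigma^*l_c=l_c-\zeta$. The other basis elements are fixed by 2).

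So all reflections act by the same involution. Over an algebraically closed field, the reflections generate the orthogonal group, which is transitive on maximal linear subspaces. This proves the last assertion, since by 1) the group $A(P)$ does not change under field extensions.
\end{proof}

\begin{rem}\label{refl}
Let $P$ be any quadric of positive dimension over $F$, and choose a reflection $\sigma$ defined over $F$. By the lemma, an $F$-automorphism of $\overline F$ acts on $A(\overline P)$ trivially if $\dim P$ is odd, and either trivially or as $\sigma^*$ if $\dim P$ is even.

Assume that $\dim P=2c$. Let $\gamma\in A(\overline P)$ be rational, and let $m\in\LL$ be its coordinate on $l_c$. Then
\begin{equation}\label{PL}
m\zeta\ \text{ is rational}\qquad\text{and}\qquad\deg(\zeta\gamma)\in m\LL .
\end{equation}
Indeed, $m\zeta=\gamma-\sigma^*\gamma$, and the relations $h\zeta=0$ and $\deg\zeta=0$ give $\deg(\zeta\gamma)=m\deg(\zeta l_c)$.
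\end{rem}

Now let $K/F$ be a separable field extension of finite degree $r$, and let $P$ be a quadric of positive dimension over $K$. The Weil transfer $X=R_{K/F}(P)$ is smooth, projective and geometrically integral. (The case $r>1$ serves only to control the finite extensions of the field in Theorem \ref{main}.) The variety $\overline X$ is a product of $r$ split quadrics, which are permuted transitively by the $F$-automorphisms of $\overline F$.

We write $h_1,\dots,h_r\in A(\overline X)$ for the hyperplane classes of the factors and set $\pt=l_0\times\dots\times l_0$. The direct sum of the $r$ corresponding line bundles is defined over $F$. Taking its Chern classes, we see that \emph{every symmetric polynomial in $h_1,\dots,h_r$ is rational}.

For a smooth $F$-scheme $Y$, a correspondence $\xi\in A(X\times Y)$ defines an $\LL$-linear map
\[\xi_*:A(\overline X)\to A(\overline Y),\qquad\gamma\mapsto pr_{Y*}(\xi\cdot pr_X^*\gamma).\]
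It preserves rationality as well as $F(X)$-rationality.

\begin{lemma}\label{corr}
Every $F(X)$-rational element of $A(\overline Y)$ is equal to $\xi_*(\pt)$ for some $\xi\in A(X\times Y)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be such an element. By Proposition \ref{theory}~3), there is a class $\xi\in A(X\times Y)$ having the same image as $\gamma$ in $A(Y_{\overline F(X)})$. This image is $\xi_*[\eta]$, where $\eta$ is the $\overline F(X)$-point of $X$ given by the generic point. By Lemma \ref{split}~2), one has $[\eta]=\pt$. It remains to note that $A(\overline Y)\to A(Y_{\overline F(X)})$ is injective. Indeed, an element of the kernel vanishes on $U\times\overline Y$ for some nonempty open $U\subset\overline X$, and $U$ has a rational point.
\end{proof}

\section{A rationality theorem}

We first describe the coefficients. Let $R=\ZZ_2[[a]]$, where $\ZZ_2$ is the ring of $2$-adic integers. Let $\theta:\LL\to R$ classify the formal group law of the Weierstrass curve with coefficients $a_1=a$, $a_3=1$ and $a_2=a_4=a_6=0$. We keep the notation $g$ for the image of $g$ in $R[[t]]$. By \cite[Chapter IV, \S 1]{Sil}, one has
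\[g(t)=2-at-7t^3+(\text{terms of degree}\geq 4).\]
Consider the ring
\[\OO=R[[y]]/(g(y)),\]
which is familiar from the Morava $E$-theory of height $2$ (see \cite{Rezk}). Write $g(y)=2-xy$, with $x=a+7y^2+\cdots$. The elements $g(y),x,y$ generate the maximal ideal of $R[[y]]$. Hence $\OO$ is a complete regular local ring of dimension $2$ with maximal ideal $\mm=(x,y)$, and
\[2=xy,\qquad x\equiv a\pmod y,\qquad\OO/y\OO=R/2R.\]

For $d\geq 1$, we set
\[M_d=\OO/y^{d-1}\mm,\]
and view it as an $\LL$-module through $\theta$. In $M_d$ one has $y^{d-1}\neq 0$ and $y^d=0$. Since $x$ is not a zero divisor in $\OO/y^{d-1}\OO$, an element of $M_d$ killed by a power of $x$ lies in $y^{d-1}M_d$, and is therefore killed by $\mm$.

The following theorem is an analogue of Vishik's Main Tool Lemma (\cite{GPQ}). For an anisotropic quadric, condition b) is the condition $i_1>1$ of \cite[Theorem 3.1]{RIC} and \cite[Theorem 3.1]{Fino}. The point is that in case b) the bound on $\dim P$ does not depend on $d$. The case $d=1$, $K=F$ corresponds to the result of Lavrenov and Sechin on the second Morava $K$-theory in characteristic $0$ (\cite{LS}).

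\begin{thm}\label{tool}
Let $Y$ be a smooth $F$-scheme and let $\rho:A(\overline Y)\to M_d$ be an $\LL$-linear map vanishing on rational elements. Let $X=R_{K/F}(P)$ with $\dim P\geq 7$, and assume that one of the following holds:
\begin{enumerate}
\item[a)] $\dim P>2d$;
\item[b)] $P$ contains a line defined over $K(P)$.
\end{enumerate}
Then $\rho$ vanishes on $F(X)$-rational elements.
\end{thm}

\begin{proof}
Set $c=[\dim P/2]$ and $e=[(\dim P-1)/2]$, so that $e\geq 3$. Fix $\xi\in A(X\times Y)$. We define an $\OO$-linear map $\phi:\OO[[t_1,\dots,t_r]]\to M_d$, vanishing on series of order $>re$, by
\[\phi(t_1^{i_1}\cdots t_r^{i_r})=\rho\,\xi_*\big(h_1^{i_1}\cdots h_r^{i_r}\cdot(l_e\times\dots\times l_e)\big).\]
Let $S$ be the subring of symmetric series. Define polynomials $T,U\in S$ by
\[T=t_1\cdots t_r,\qquad\prod_{i=1}^r(t_i-y)=T-yU.\]
Then $\rho\,\xi_*(\pt)=\phi(T^e)$, and by Lemma \ref{corr} we have to show that this element is zero. The next lemma uses neither a) nor b).

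\begin{lemma}\label{key}
1) For every $s\in S$, one has $\phi(Ts)\in yM_d+y^{d-1}M_d$.

2) One has $\phi(T^e)=y\,\phi(T^{e-1}U)=y^e\phi(U^e)$.
\end{lemma}

\begin{proof}
Let $s$ be a symmetric polynomial with integer coefficients. By Lemma \ref{split}~2), the element
\[s(h_1,\dots,h_r)\prod_ig(h_i)\cdot(l_e\times\dots\times l_e)=s(h_1,\dots,h_r)\,(h_1\cdots h_r)^{c+1}\]
is rational. So is its image under $\xi_*$, which is therefore killed by $\rho$. By linearity, $\phi\big(s\prod_ig(t_i)\big)=0$ for every $s\in S$.

Since $g(y)=0$, we can write $g(t)=(t-y)B(t)$ with $B\in\OO[[t]]$. One has $B(0)=-x$. Modulo $\mm$, the series $g(t)$ is $t^3$ times a unit, so $B(t)$ is $t^2$ times a unit. Set
\[C=\prod_iB(t_i)\in S,\qquad\psi(s)=\phi\big((T-yU)s\big)\quad\text{for }s\in S.\]
The relation just obtained says that $\psi$ vanishes on the ideal $CS$.

The constant term of $C$ is $(-x)^r$. Hence a high enough power of $x$ is congruent modulo $CS$ to a series of order $>re$. It follows that the values of $\psi$ are killed by a power of $x$. Thus they lie in $y^{d-1}M_d$, which proves 1), and they are killed by $\mm$.

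Consequently, $\psi$ factors through the ring of symmetric series with coefficients in $\OO/\mm$. In that ring, $C$ is $T^2$ times a unit. So $\psi$ vanishes on $T^2S$. As $e\geq 3$, we get $\psi(T^{e-1})=0$, which is the first equality of 2). Finally, $y\psi=0$ means that $y\phi(Ts)=y^2\phi(Us)$ for all $s\in S$. Applying this $e-1$ times gives the second equality.
\end{proof}

We return to the theorem. In case a), one has $e\geq d$, so $\phi(T^e)=y^e\phi(U^e)=0$.

In case b), let $J\subset M_d$ be the $\OO$-submodule generated by the images under $\rho$ of all $F(X)$-rational elements. The projection $X_K\to P$ is dominant, so the field $K\otimes_FF(X)$ contains $K(P)$, and $P$ contains a line over it. The Weil transfer of this line is a smooth subvariety of $X_{F(X)}$. Hence $l_1\times\dots\times l_1$ is $F(X)$-rational, and so is its product with any symmetric polynomial in the $h_i$. Therefore $\phi(T^{e-1}U)\in J$, and Lemma \ref{key} gives $\rho\,\xi_*(\pt)\in yJ$. This holds for every $\xi$, so $J\subset yJ$ by Lemma \ref{corr}. Since $y^d=0$ in $M_d$, we get $J=0$.
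\end{proof}

\section{A stronger version for quadrics}

In this section we take for $Y$ a quadric, and we gain one dimension in condition a). This gain is what produces odd $u$-invariants.

Fix an integer $u\geq 8$ and set $d=[(u-1)/2]$. Let $Q$ be the quadric of a $u$-dimensional form over $F$. We define an $\LL$-linear map $\rho_Q:A(\overline Q)\to M_d$ on the basis of Lemma \ref{split} by
\[\rho_Q(l_j)=y^{d-1-j}\qquad(0\leq j\leq d-1),\]
and by sending all other basis elements to $0$. Then $\rho_Q(\beta(h)\,l_{d-1})=\beta(y)$ for every $\beta\in\LL[[t]]$. Since $g(y)=0$, Lemma \ref{split}~2) shows that $\rho_Q$ kills every power of $h$.

\begin{defi}
The quadric $Q$ is \emph{firm} if $\rho_Q$ vanishes on rational elements.
\end{defi}

For even $u$, there are two choices for the basis element $l_d$. They are exchanged by a reflection defined over $F$, so firmness does not depend on the choice.

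\begin{lemma}\label{basic}
1) A firm quadric is anisotropic.

2) Over the rational function field generated by its coefficients, the generic $u$-dimensional form has a firm quadric.

3) Firmness is preserved by purely transcendental extensions, by separable extensions of odd degree, and by filtered unions of fields.
\end{lemma}

\begin{proof}
A rational point has class $l_0$, and $\rho_Q(l_0)=y^{d-1}\neq 0$. This proves 1).

The variety of pairs consisting of a quadratic form on $V$ and a zero of that form in $\PP(V)$ is a vector bundle over $\PP(V)$. By Proposition \ref{theory}~2) and 3), the $\LL$-algebra $A(Q)$ of the generic quadric is therefore generated by $h$. This proves 2).

In 3), the first and the last case follow from Proposition \ref{theory}. Let $\gamma\in A(\overline Q)$ be defined over a separable extension of odd degree. Its norm is rational. By Remark \ref{refl}, the norm is $i\gamma+j\sigma^*\gamma$ for some integers $i,j$ with odd sum, where $\sigma$ is a reflection defined over $F$. Applying $i-j\sigma^*$, we see that $(i^2-j^2)\gamma$ is rational. Odd integers are invertible in $\OO$, so $\rho_Q(\gamma)=0$.
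\end{proof}

\begin{thm}\label{firm}
Let $Q$ be a firm quadric over $F$, and let $X=R_{K/F}(P)$, where $r=[K:F]$ is $1$ or even. Assume that $\dim P>\dim Q$, or that $\dim P\geq 7$ and $P$ contains a line defined over $K(P)$. Then $Q_{F(X)}$ is firm.
\end{thm}

\begin{proof}
By Lemma \ref{split}~1), we have to show that $\rho=\rho_Q$ vanishes on $F(X)$-rational elements. In all cases $\dim P\geq 7$, so Theorem \ref{tool} applies unless
\[u=2d+1,\qquad\dim Q=2d-1,\qquad\dim P=2d.\]
We assume that we are in this case. Then $d\geq 4$.

Fix $\xi\in A(X\times Q)$ and use the notation of the proof of Theorem \ref{tool}, with $e=d-1$. By Lemma \ref{key}, we have
\begin{equation}\label{crit}
\rho\,\xi_*(\pt)=y^{d-1}\phi(U^{d-1})\qquad\text{and}\qquad\phi(TS)\subset yM_d.
\end{equation}
So it suffices to prove that $\phi(U^{d-1})\in\mm M_d$.

\medskip

Assume first that $r$ is even. Modulo $y$, one has $U\equiv\sum_iT/t_i$, and the product of two distinct terms of this sum is divisible by $T$. By \eqref{crit}, the element $\phi(U^{d-1})$ is therefore congruent modulo $yM_d$ to
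\[\sum_{i=1}^r\phi\big((T/t_i)^{d-1}\big)=\sum_{i=1}^r\rho\,\xi_*(l_0\times\dots\times l_{d-1}\times\dots\times l_0),\]
where $l_{d-1}$ is in the $i$th position. The $F$-automorphisms of $\overline F$ permute these $r$ product classes transitively. They commute with $\xi_*$, and they act trivially on $A(\overline Q)$ because $\dim Q$ is odd. Hence the $r$ terms are equal, and their sum lies in $2M_d\subset\mm M_d$.

\medskip

Assume now that $r=1$. Then $X=P$ and $U=1$. Suppose, for a contradiction, that $\phi(1)$ is a unit of the ring $M_d$. Consider the class $\zeta=g(h)l_d-h^d\in A(\overline P)$ of Lemma \ref{split}~3), and write
\[z=\xi_*(\zeta)=\alpha(h)+\beta(h)\,l_{d-1}\in A(\overline Q),\qquad\alpha,\beta\in\LL[t].\]
Set $b=\beta(y)\in\OO$, so that $\rho(z)$ is the class of $b$. Since $\xi_*(h^d)$ is rational, one has
\[\rho(z)=2\,\rho\,\xi_*(l_d)+\phi\big((g(t)-2)/t\big).\]
By \eqref{crit} and the relation $2=xy$, this is congruent to $-a\,\phi(1)$ modulo $yM_d$. Therefore
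\begin{equation}\label{order}
b\equiv(\text{unit})\cdot x\pmod{y\OO}.
\end{equation}

\begin{lemma}\label{four}
For every $i\geq 0$, one has $\theta(\deg(zh^i))\in 4R$.
\end{lemma}

\begin{proof}
The element $\gamma=pr_{P*}(\xi\cdot pr_Q^*h^i)\in A(\overline P)$ is rational. Let $m\in\LL$ be its coordinate on $l_d$. By the projection formula and \eqref{PL}, one has
\[\deg(zh^i)=\deg(\zeta\gamma)\in m\LL.\]
By \eqref{PL} again, $mz=\xi_*(m\zeta)$ is rational. Since $Q$ is firm, we get $\theta(m)b\in y^{d-1}\OO$. The element $y$ is prime in $\OO$, and by \eqref{order} it does not divide $b$. Hence $y^{d-1}$ divides $\theta(m)$. Since $2=xy$ and $\OO/y\OO=R/2R$, the $y$-adic valuation of $\OO$ restricts to the $2$-adic valuation of $R$. So $\theta(m)\in 2^{d-1}R\subset 4R$.
\end{proof}

We can now finish the proof. By \eqref{push}, the push-forward of $z$ to $\PP^{2d}$ is
\[t\,g(t)\alpha(t)+t^{d+1}\beta(t)\in\LL[t]/(t^{2d+1}).\]
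The matrix $(\deg t^{i+j})_{0\leq i,j\leq 2d}$ has entries $1$ for $i+j=2d$ and $0$ for $i+j>2d$, so it is invertible over $\LL$. Hence the coefficients of this push-forward are $\LL$-linear combinations of the elements $\deg(zh^i)$. By Lemma \ref{four}, we get
\[g(t)\alpha(t)+t^d\beta(t)\in(4,t^{2d})\subset R[[t]].\]
Substituting $t=y$ and using $4=x^2y^2$, we find $y^db\in(x^2,y^{2d})$ in $\OO$. As $y$ is not a zero divisor modulo $x^2$, it follows that $b\in(x^2,y^d)$. This contradicts \eqref{order}.
\end{proof}

\section{Main theorem}

The following theorem determines the $u$-invariants which occur for a given $\nu\geq 3$. Like the fields of \cite{Mer}, \cite{Izh} and \cite{Vu}, our field is the union of a Merkurjev tower. The property carried through the tower is firmness.

\begin{thm}\label{main}
Let $k$ be a field of any characteristic, and let $n\geq 3$ and $u\geq 2^n$ be integers. There is a field extension $F/k$ such that
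\[u(K)=u\qquad\text{and}\qquad\nu(K)=n\]
for every finite separable extension $K/F$. Moreover, the absolute Galois group of $F$ is a pro-$2$ group, and every anisotropic form over $k$ of dimension $\leq 2^n$ stays anisotropic over $F$. In characteristic $\neq 2$, the field $F$ has cohomological dimension $n$.
\end{thm}

\begin{proof}
We begin with the lemma which keeps $\nu$ from dropping. For $K=F$ it is Hoffmann's separation theorem (\cite{Hof}). The argument follows the idea of the proof by Rost's degree formula (see \cite{MerD}).

\begin{lemma}\label{sep}
Let $Z$ be an anisotropic quadric over a field $F$, and let $X=R_{K/F}(P)$. If $\dim Z<2^n-1\leq\dim P$, then $Z_{F(X)}$ is anisotropic.
\end{lemma}

\begin{proof}
Let $\theta_n:\LL\to\mathbb{F}_2$ classify the Honda formal group law of height $n$. It sends $[2](t)$ to $t^{2^n}$. It factors through a graded homomorphism to $\mathbb{F}_2[v_n]$, with $v_n$ of dimension $2^n-1$, so it kills $\LL_j$ for $0<j<2^n-1$. By Springer's theorem (\cite[Corollary 18.5]{EKM}), all zero-cycles on $Z$ have even degree. By Proposition \ref{theory}~4) and Remark \ref{gen}, the map $\theta_n\circ\deg$ therefore vanishes on $A(Z)$.

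On the other hand, there is $\gamma\in A(X)$ whose image in $A(\overline X)$ is $(h_1\cdots h_r)^{\dim P-2^n+1}$. Applying \eqref{push} to each factor gives $\theta_n(\deg\gamma)=1$.

Suppose that $Z$ has an $F(X)$-point, and lift the class of this point to $\xi\in A(X\times Z)$. The element $w=pr_{X*}(\xi)\in A(X)$ restricts to $1$ at the generic point. By Remark \ref{gen}, $w-1$ is nilpotent, so $w$ is invertible. By the projection formula, the element $pr_{Z*}(\xi\cdot pr_X^*(\gamma w^{-1}))$ of $A(Z)$ has degree $\deg\gamma$. This is a contradiction.
\end{proof}

Call a field extension \emph{harmless} if it preserves the firmness of quadrics of $u$-dimensional forms and the anisotropy of forms of dimension $\leq 2^n$. By Lemma \ref{basic} and Springer's theorem, purely transcendental extensions and separable extensions of odd degree are harmless. So are towers and filtered unions of harmless extensions.

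Call a variety over a field $E$ \emph{admissible} if it is a finite product of Weil transfers $R_{K_i/E}(P_i)$, where each $K_i$ lies in a Galois extension of $E$ of $2$-power degree, and each $P_i$ is the quadric of a $(u+1)$-dimensional form or of an $(n+1)$-fold Pfister form. Admissibility is preserved by extension of the base field.

We claim that the function field of an admissible variety is a harmless extension. Consider first a single factor $R_{K/E}(P)$. The degree $[K:E]$ is $1$ or even. In the first case, $\dim P=u-1$. In the second case, $\dim P=2^{n+1}-2\geq 14$, and the form is hyperbolic over $K(P)$, so that $P$ contains a line over $K(P)$. In both cases $\dim P\geq 2^n-1$. Thus Theorem \ref{firm} and Lemma \ref{sep} apply. The claim follows by induction on $\sum_i[K_i:E]$.

\medskip

We now construct a chain of fields
\[k=F_0\subset F_0'\subset F_0''\subset F_1\subset F_1'\subset F_1''\subset F_2\subset\cdots\]
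by repeating three steps.
\begin{enumerate}
\item[1)] The field $F_i'$ is purely transcendental over $F_i$. Its variables are the coefficients of a generic $u$-dimensional form $q_i$ and the $n$ parameters of a generic $n$-fold Pfister form $\pi_i$.
\item[2)] The field $F_i''$ is the fixed field, in a separable closure of $F_i'$, of a Sylow pro-$2$ subgroup of the absolute Galois group.
\item[3)] Choose one representative of each isomorphism class of admissible varieties over $F_i''$. The field $F_{i+1}$ is the filtered union of the function fields of the finite products of distinct representatives.
\end{enumerate}
Let $F$ be the union of the chain. Each step is harmless, so $F/k$ is harmless.

Let $K/F$ be finite and separable. For some $i$, there is a finite separable extension $K_0/F_i''$ with $K=K_0\otimes_{F_i''}F$. In particular, $[K:F]$ is a power of $2$, so the absolute Galois group of $F$ is a pro-$2$ group. For a field $E$ between $F_i''$ and $F$, we write $K_0E$ for the subfield $K_0\otimes_{F_i''}E$ of $K$.

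Let $p$ be a $(u+1)$-dimensional form or an $(n+1)$-fold Pfister form over $K$. It comes from a form of the same kind over $K_0F_j''$ for some $j\geq i$. The Weil transfer of the quadric of that form is admissible over $F_j''$, so it has a point over $F_{j+1}$. Hence $p$ is isotropic. Since an anisotropic form has nondegenerate subforms of every smaller dimension, we get $u(K)\leq u$ and $\nu(K)\leq n$.

For the opposite inequalities, note that the variables of $F_{i+1}'$ remain algebraically independent over $K_0F_{i+1}$. Over $K_0F_{i+1}'$, the form $\pi_{i+1}$ is therefore anisotropic, and the quadric of $q_{i+1}$ is firm by Lemma \ref{basic}~2). After composition with $K_0$, each later step of the chain is still purely transcendental, or a union of separable extensions of odd degree, or a union of function fields of admissible varieties. So $K/K_0F_{i+1}'$ is harmless. Thus $q_{i+1}$ and $\pi_{i+1}$ are anisotropic over $K$, and we get $u(K)=u$ and $\nu(K)=n$.

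Finally, in characteristic $\neq 2$, one has $H^n(F,\ZZ/2)\neq 0$ and $H^{n+1}(F,\ZZ/2)=0$ by \cite{Voe}. For a pro-$2$ Galois group, this means that the cohomological dimension is $n$.
\end{proof}

\begin{cor}
Fix a characteristic different from $2$. A pair of integers $(n,u)$ is equal to $(\nu(F),u(F))$ for some field $F$ of that characteristic if and only if one of the following holds:
\begin{enumerate}
\item[1)] $(n,u)=(0,1)$ or $(n,u)=(1,2)$;
\item[2)] $n=2$ and $u$ is an even number $\geq 4$;
\item[3)] $n\geq 3$ and $u\geq 2^n$.
\end{enumerate}
\end{cor}

\begin{proof}
The inequality $u\geq 2^n$ is clear, and the other restrictions, for $n\leq 2$, are classical (\cite[Chapter XI, \S 6]{Lam}). The pairs in 1) are realized by an algebraically closed field and by the field of Laurent series over it. The pairs in 2) are realized by Merkurjev's fields (\cite{Mer}, \cite[Theorem 38.4]{EKM}), and the pairs in 3) by Theorem \ref{main}.
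\end{proof}

\begin{rem}
In characteristic $0$, the level can be prescribed as well. The level $s$ of a nonreal field $F$ is a power of $2$, and $s\leq 2^{\nu(F)}$ because the sum of $s$ squares is an anisotropic Pfister form. Conversely, let $s\leq 2^n$ be a power of $2$. By a theorem of Pfister (\cite[Chapter XI, \S 2]{Lam}), there is a field $k$ of characteristic $0$ and level $s$. The field $F$ given by Theorem \ref{main} then has level $s$ too.
\end{rem}

\end{document}
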